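\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\heat}{(\partial_t-\Delta)}

\title{\bf Distance and gradient estimates on singular K\"ahler varieties:
Attaching and contracting cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\parskip=8pt

\begin{abstract}
We prove, in all dimensions, that the K\"ahler-Ricci flow emerges from each divisorial contraction and flip continuously in the Gromov-Hausdorff sense, starting at the metric completion of the regular part. The method is to attach a thin cusp along the singular set and let the flow contract it. The gradient estimate needed for this also shows that singular K\"ahler-Einstein metrics on projective varieties define RCD spaces homeomorphic to the underlying varieties.
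\end{abstract}

\section{Introduction}

A K\"ahler-Ricci flow is a family of K\"ahler metrics satisfying
\begin{equation}\label{KRF}
\p_t\,\om(t)=-\Ric(\om(t)).
\end{equation}
Song and Tian \cite{ST} showed that on a projective variety the flow can be continued through the divisorial contractions and flips of the minimal model programme. At each such time the metrics converge to a current which is smooth on a Zariski open set. The flow restarts from this current on a new variety, which is usually singular. They conjectured that the process is also continuous as an evolution of metric spaces.

This paper concerns the restart. We ask whether the new flow has the expected metric space as its limit when time runs back to the moment of surgery. The relevant initial data are the following.

\begin{defn}\label{datadef}
Let $X$ be a normal $\Q$-factorial projective variety of dimension $n$ with log terminal singularities. Let $H$ be a big and semi-ample $\Q$-divisor such that
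\begin{enumerate}
\item[(a)] $H+tK_X$ is ample for small $t>0$;
\item[(b)] $K_X+\Gamma\sim_\Q\beta H$ for some $\beta>0$ and some effective $\Q$-divisor $\Gamma$ with $(X,\Gamma)$ Kawamata log terminal (klt).
\end{enumerate}
Let $\theta\geq0$ be the curvature of the Fubini-Study metric on $H$ induced by a free multiple, and let $\Omega$ be the volume form given by a smooth Hermitian metric on $K_X$. A positive current $\om_0=\theta+\ddb\vph_0$ is \emph{admissible} if $\vph_0$ is bounded, $\om_0^n/\Omega\in L^p(\Omega)$ for some $p>1$, and $\om_0$ is a smooth K\"ahler metric on a nonempty Zariski open set $U\subset X_{\rm reg}$.
\end{defn}

Conditions (a) and (b) hold whenever $H$ is ample, and also after a flip. By \cite{ST}, an admissible current generates a unique weak K\"ahler-Ricci flow, which is smooth on $X_{\rm reg}$ for small $t>0$. Deleting a proper analytic subset from a K\"ahler manifold does not alter distances, so the completion of $(U,\om_0)$ is independent of the choice of $U$.

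\begin{thm}\label{mainthm}
Let $\om(t)$ be the weak K\"ahler-Ricci flow starting at an admissible current $\om_0$. Then the metric completions of $(U,\om_0)$ and, for small $t>0$, of $(X_{\rm reg},\om(t))$ are compact, and
$$\overline{(X_{\rm reg},\om(t))}\longrightarrow\overline{(U,\om_0)}$$
in the Gromov-Hausdorff sense as $t\downarrow0$.
\end{thm}

No curvature bound is assumed. Some control on the initial volume is needed, since Topping \cite{T} constructed flows on closed surfaces which start at a metric with hyperbolic cusps and have diameter comparable to $-\log t$.

\begin{cor}\label{mmpcor}
Suppose that the flow of \cite{ST}, started in an ample rational class, performs the divisorial contraction or the flip $X^-\dashrightarrow X$ of an extremal ray at time $T_0$. Then as $t\downarrow T_0$, the completion of $(X_{\rm reg},\om(t))$ converges in the Gromov-Hausdorff sense to the completion of the smooth part of $\lim_{t\uparrow T_0}\om(t)$.
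\end{cor}

This proves the forward half of the continuity conjectured by Song and Tian. We make no claim about the Gromov-Hausdorff limit as $t\uparrow T_0$, or about the topology of the limit space.

Song and Weinkove \cite{SW} proved continuity from both sides when exceptional projective spaces are contracted to smooth or orbifold points, and Song and Yuan \cite{SY} treated flips with Calabi symmetry. More recently, Deruelle, Guedj, Guenancia and Zeriahi \cite{DGGZ} gave sufficient conditions for a flow on a smooth manifold to come out of a metric space defined by a current. See also \cite{FR} for surfaces and \cite{CHL} for conical singularities. Estimates of the type proved by Guo, Phong, Song and Sturm \cite{GPSS1} yield subsequential limits. The difficulty in identifying those limits is that curves running close to $X\setminus U$ might be short cuts at every positive time.

We exclude short cuts using the idea of \cite{T}: a cusp can be truncated arbitrarily far out and then flowed, with estimates which do not depend on the truncation. In \cite{T} the cusp is part of the data, whereas we attach it ourselves. It sends $X\setminus U$ to infinity, so that distance functions can be cut off at almost no cost to their gradient. The flow then contracts the cusp, and a thin cusp leaves almost no trace. Meanwhile we carry the cut-off distance function forward by the heat equation.

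On a closed manifold, the heat equation coupled with Ricci flow preserves Lipschitz constants (see \cite{MT}). On a singular variety this is a substantial problem even for Einstein metrics, because the gradient might blow up at the singular set. The next result resolves it. We write $\om_X$ for the Fubini-Study metric of a projective embedding, $\Delta=g^{j\bar k}\p_j\p_{\bar k}$ and $R=g^{j\bar k}R_{j\bar k}$.

\begin{thm}\label{gradthm}
Let $X$ be a normal projective variety, and let $\om(t)$, $t\in[t_0,t_1]$, be a smooth K\"ahler-Ricci flow on $M=X_{\rm reg}$. Suppose that for some $c,N,\Lambda>0$,
\begin{enumerate}
\item[(i)] $\om(t)=\theta+t\chi+\ddb\vph(t)$, where $\theta,\chi$ are smooth closed $(1,1)$-forms on $X$ and $\vph$ is bounded;
\item[(ii)] $\om(t)\geq c\,\mathrm{dist}(\cdot,X\setminus M)^N\om_X$, with distance measured in projective space;
\item[(iii)] $R\geq-\Lambda$.
\end{enumerate}
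Then for each real $f\in C_c^\infty(M)$ there is a smooth real solution of $\p_th=\Delta h$ on $M\times[t_0,t_1]$ with $h(t_0)=f$, such that
$$|\p h|_{\om(t)}\leq\sup_M|\p f|_{\om(t_0)}
\qquad\text{and}\qquad
(t-t_0)|\p h|^2_{\om(t)}+h^2\leq\sup_Mf^2.$$
\end{thm}

Condition (ii) is omitted if $X$ is smooth.

The theorem applies in particular to the singular K\"ahler-Einstein metrics of \cite{EGZ,BBEGZ}. These have been conjectured to satisfy their Ricci curvature bound in the synthetic sense, and to induce the topology of the variety; see \cite{Sz}. We obtain this conjecture as a consequence.

\begin{thm}\label{KEthm}
Let $X$ be a normal projective variety of dimension $n$ with log terminal singularities, and let $\om$ be a singular K\"ahler-Einstein metric with bounded potentials in the class of an ample line bundle. Then the completion of $(X_{\rm reg},\om)$, with its volume measure, is a noncollapsed $\mathrm{RCD}(\kappa,2n)$ space, where $\kappa$ is the Einstein constant. It is homeomorphic to $X$.
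\end{thm}

The earlier results known to us require a smoothing \cite{DS}, a crepant resolution \cite{So}, an approximation by constant scalar curvature metrics \cite{Sz}, a positivity condition on the relative anticanonical bundle of a resolution \cite{GS}, or dimension at most three \cite{FGS}. The reduction of Theorem \ref{KEthm} to a gradient bound for eigenfunctions is due to Sz\'ekelyhidi \cite{Sz}, using \cite{Ho,GPSS2}. Our contribution is that bound.

Section \ref{heatsect} contains the proof of Theorem \ref{gradthm}. In Section \ref{cuspsect} we attach and truncate the cusps, and prove Theorem \ref{mainthm} and Corollary \ref{mmpcor}. The central step there is Lemma \ref{distlemma}. Einstein metrics are treated in Section \ref{KEsect}.

Throughout, lengths are normalised so that a smooth real function is $1$-Lipschitz precisely when $|\p f|\leq1$. We fix a smooth function $\zeta:\mathbb R\to[0,1]$ with $\zeta=1$ on $(-\infty,1]$, $\zeta=0$ on $[3,\infty)$ and $|\zeta'|\leq1$.

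\section{Heat flow across the singular set}\label{heatsect}

In this section we work under the hypotheses of Theorem \ref{gradthm}. We may suppose that $X$ is singular, since otherwise the classical maximum principle gives the result. Integrals of functions are taken with respect to $\om(t)^n$, and $\iint$ denotes integration over $M\times[t_0,t_1]$. By (i) the volume is bounded, and by (iii),
$$\p_t\,\om^n=-R\,\om^n\leq\Lambda\,\om^n.$$

\subsection{Cut-off functions}

Choose sections $s_j$ of some $\mathcal O_X(d)$ whose common zero set is $X\setminus M$, scaled so that
$$\psi:=\log\sum|s_j|^2\leq-1.$$
Then $\ddb\psi\geq-C\om_X$, and the functions $\eta_k:=\zeta(-\psi/k)$ have compact support in $M$. It is standard that the singular set has zero capacity. We need a logarithmic improvement, which holds because the singular set has complex codimension at least two.

\begin{lemma}\label{cutlemma}
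We have $\sup_t\int|\p\psi|^2<\infty$. Consequently $\int|\p\eta_k|^2\to0$ uniformly in $t$. Moreover, if $q\geq0$ and $\iint q<\infty$, then
$$\iint|\p\eta_k|^2\log^2(e+q)\to0\qquad\text{as }k\to\infty.$$
\end{lemma}

\begin{proof}
Take a resolution $\pi:Y\to X$ which is an isomorphism over $M$ and makes the ideal $(s_j)$ locally principal. On $Y$ we have $\ddb\psi=\gamma+2\pi[E]$, where $\gamma$ is a smooth form and $E$ is a divisor whose image in $X$ has dimension at most $n-2$. The potentials of $\om$ are bounded, so by Bedford-Taylor theory \cite{BT}, $\gamma\wedge\om^{n-1}$ does not charge $E$ and its integral is cohomological:
$$\int_M\gamma\wedge\om^{n-1}=-2\pi\int_E(\theta+t\chi)^{n-1}=0.$$
The function $(\psi+k)_+=\max(\psi,-k)+k$ has compact support in $M$. Integration by parts therefore gives
$$\int_{\{\psi>-k\}}i\p\psi\wedge\pb\psi\wedge\om^{n-1}
=-\int_M\max(\psi,-k)\,\gamma\wedge\om^{n-1}
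\leq C\int_Y|\psi|\,\om_Y\wedge\om^{n-1},$$
where $\om_Y$ is a K\"ahler form on $Y$. Since $\psi$ is quasi-plurisubharmonic and $\vph$ is bounded, the Chern-Levine-Nirenberg inequality bounds the right-hand side uniformly in $t$. This proves the first two assertions.

On the support of $\p\eta_k$ we have $k\leq-\psi\leq3k$, and $|\p\eta_k|\leq|\p\psi|/k$. By (ii), $|\p\psi|^2\leq e^{C_1k}$ there. Where $e+q\leq e^{2C_1k}$, the integrand in the last assertion is at most $4C_1^2|\p\psi|^2$. Elsewhere $|\p\psi|^2\leq(e+q)^{1/2}$, and the integrand is at most $C(e+q)$. We conclude by dominated convergence.
\end{proof}

\begin{lemma}\label{MPlemma}
If $u$ is smooth and real on $M\times[t_0,t_1]$, with $\heat u\leq0$ and $\iint|\p u|^2<\infty$, then
$$\int u_+(t)\leq e^{\Lambda(t-t_0)}\int u_+(t_0).$$
\end{lemma}

\begin{proof}
For smooth convex $G\geq0$ with $0\leq G'\leq1$, we have
$$\frac{d}{dt}\int\eta_kG(u)\leq\int|\p\eta_k||\p u|+\Lambda\int\eta_kG(u).$$
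Integrate in time, let $G(s)$ decrease to $s_+$, and then let $k\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{gradthm}}

In order to apply Lemma \ref{MPlemma} to the gradient of $h$, we need the Hessian of $h$ to be square integrable. We first control its $(0,2)$ part. For this we add a small complete metric, as in the $L^2$ theory of Andreotti-Vesentini and Demailly \cite{AV,De}. The price is that the resulting solution might not be real.

{\bf Claim 1:} There is a smooth \emph{complex-valued} solution of $\p_th=\Delta h$ with $h(t_0)=f$ and
$$\iint\left(|h|^2+|\pb h|^2+A^2\right)<\infty,
\qquad\text{where }A:=|\nabla_{\bar j}\nabla_{\bar k}h|.$$

\emph{Proof of Claim 1:}
Set $r=\log(-\psi)$, which is a proper function on $M$. For large $C$, the form $\om_P:=C\om_X-\ddb r$ is K\"ahler and $\om_P\geq i\p r\wedge\pb r$. Fix $\ep>0$ and let $\tilde g(t)$ be the K\"ahler metric $\om(t)+\ep\om_P$. We keep the \emph{original} volume form, and so define
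$$\dv V:=(\det g)^{-1}\p_j(V^j\det g)$$
for vector fields of type $(1,0)$. Consider the problem
\begin{equation}\label{approxheat}
\p_th=\dv V,\qquad V^j:=\tilde g^{j\bar k}\p_{\bar k}h,\qquad h(t_0)=f.
\end{equation}
This is a linear parabolic equation with principal part $\Delta_{\tilde g}$. Write $Q=|\pb h|_{\tilde g}^2$, and for the moment compute $A$ with respect to $\tilde g$ as well.

Solve \eqref{approxheat} with zero boundary values on smooth relatively compact domains exhausting $M$. These solutions satisfy
$$\frac d{dt}\int|h|^2\leq-2\int Q+\Lambda\int|h|^2.$$
By local parabolic estimates, a subsequence converges to a smooth solution on $M\times[t_0,t_1]$, with $\iint(|h|^2+Q)\leq C$ independently of $\ep$.

Since $\p_t\tilde g=-\Ric(\om)$, we have
$$\p_tQ=R_{j\bar k}V^j\overline{V^k}+2\,\mathrm{Re}\,\bar V(\dv V).$$
We express $\bar V(\dv V)$ in two ways. Differentiating the definition of the divergence gives
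$$\bar V(\dv V)=\dv\big(\overline{V^k}\p_{\bar k}V\big)
-\p_{\bar k}V^j\,\overline{\p_{\bar j}V^k}-R_{j\bar k}V^j\overline{V^k}.$$
In normal coordinates for $\tilde g$ we have $\p_{\bar k}V^j=h_{\bar j\bar k}$, so the middle term is $-A^2$. On the other hand, \eqref{approxheat} gives
$$\mathrm{Re}\,\bar V(\dv V)=\mathrm{Re}\dv\big(\overline{\p_th}\,V\big)-|\p_th|^2.$$
When we use each expression once, the Ricci terms cancel:
$$\p_tQ=-A^2-|\p_th|^2+\mathrm{Re}\dv W,
\qquad|W|_{\tilde g}\leq\sqrt Q\,(A+|\p_th|).$$
Multiply by $\eta^2$, where $\eta=\zeta(r/m)$, and integrate. Then
$$\frac d{dt}\int\eta^2Q+\frac12\int\eta^2A^2
\leq4\int|\p\eta|^2_{\tilde g}\,Q+\Lambda\int\eta^2Q.$$
Here $|\p\eta|^2_{\tilde g}\leq(\ep m^2)^{-1}$. Letting $m\to\infty$, we find that
$$\frac12\iint A^2\leq\int|\p f|^2_{\om(t_0)}+\Lambda\iint Q\leq C,$$
again independently of $\ep$. As $\ep\downarrow0$, the operator in \eqref{approxheat} converges locally smoothly to $\Delta$. Local estimates and Fatou's lemma now prove the claim.

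From now on all norms are those of $\om(t)$. To control the remaining derivatives we measure them in a cigar metric, whose slow growth matches Lemma \ref{cutlemma}. For $\delta\in(0,1]$ and $q\geq0$, set
$$a(q)=\frac1{1+\delta q},\qquad
\Phi(q)=\int_0^q\frac{\log(1+\delta s)}{\delta s}\,ds.$$
Then $\Phi$ is concave, $0\leq\Phi(q)\leq q$ and $\Phi'+q\Phi''=a$. From the inequality $\log(1+x)\leq x/\sqrt{1+x}$ we obtain
\begin{equation}\label{cigar}
\frac{(\Phi')^2}a\leq1,\qquad\frac{q(\Phi')^2}a\leq\frac2\delta\log^2(e+q).
\end{equation}

{\bf Claim 2:} The solution $h$ is real.

\emph{Proof of Claim 2:}
Evaluate $a$ and $\Phi$ at $q=|h|^2$. The one-form $\sigma=i\Phi'h\,d\bar h$ satisfies $d\sigma=ia\,dh\wedge d\bar h$, so
$$n\,d\sigma\wedge\om^{n-1}=a\,(|\p h|^2-|\pb h|^2)\,\om^n.$$
By Stokes' theorem,
\begin{align*}
\int\eta_k^2a(|\p h|^2-|\pb h|^2)
&\leq2\int\eta_k|\p\eta_k|\,\Phi'\sqrt q\,(|\p h|+|\pb h|)\\
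&\leq\frac12\int\eta_k^2a(|\p h|^2+|\pb h|^2)+4\int|\p\eta_k|^2\frac{q(\Phi')^2}a.
\end{align*}
After integration in time, the last term tends to zero as $k\to\infty$, by \eqref{cigar} and Lemma \ref{cutlemma}. Thus $\iint a|\p h|^2\leq3\iint|\pb h|^2$. Letting $\delta\downarrow0$ shows that all of $dh$ is square integrable. Lemma \ref{MPlemma} now applies to $\pm\mathrm{Im}\,h$, which vanish at time $t_0$, and the claim follows.

{\bf Claim 3:} The function $B:=|\nabla_j\nabla_{\bar k}h|$ satisfies $\iint B^2<\infty$.

\emph{Proof of Claim 3:}
As $h$ is real, $Q=|\p h|^2$ obeys the Bochner formula for the flow \eqref{KRF}:
\begin{equation}\label{bochner}
\heat Q=-A^2-B^2,\qquad|\p Q|\leq\sqrt Q\,(A+B).
\end{equation}
Now evaluate $a$ and $\Phi$ at $Q$. Using $-Q\Phi''=\Phi'-a\geq0$ and \eqref{cigar}, we get
\begin{align*}
\heat\Phi(Q)&\leq-\Phi'(A^2+B^2)+(\Phi'-a)(A+B)^2\\
&=2\Phi'AB-a(A+B)^2\ \leq\ 2A^2-\frac a2(A+B)^2.
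\end{align*}
We also have
$$\int\eta_k^2\,\Delta\Phi(Q)\leq\frac14\int\eta_k^2a(A+B)^2+4\int|\p\eta_k|^2\frac{Q(\Phi')^2}a.$$
Combine these, integrate in time and let $k\to\infty$, using Lemma \ref{cutlemma} with $q=Q$. The result is
$$\frac14\iint a(A+B)^2\leq\int Q(t_0)+\Lambda\iint Q+2\iint A^2.$$
The right-hand side is finite by Claim 1, and does not depend on $\delta$. Letting $\delta\downarrow0$ proves the claim.

By \eqref{bochner}, the function $u=\sqrt{1+Q}$ satisfies $\heat u\leq0$ and $|\p u|\leq A+B$. Lemma \ref{MPlemma}, applied to $u-\sup u(t_0)$, gives the first estimate of the theorem. The same lemma gives $|h|\leq\sup|f|$. Therefore the subsolution $(t-t_0)Q+h^2-\sup f^2$ has square integrable gradient, and one more application of Lemma \ref{MPlemma} gives the second estimate. \qed

\section{Flows with cusps attached}\label{cuspsect}

\subsection{Weak flows away from a divisor}

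Take the data of Definition \ref{datadef}, and write $M=X_{\rm reg}$, $\chi=\ddb\log\Omega$ and $\theta_t=\theta+t\chi$. We may choose $T>0$ and $\Omega$ so that $\theta_{2T}$ is K\"ahler. Then $\theta_t\geq\theta/2$ for $t\in[0,T]$. The flow is $\om(t)=\theta_t+\ddb\vph$, where
\begin{equation}\label{MAflow}
\p_t\vph=\log\frac{(\theta_t+\ddb\vph)^n}\Omega.
\end{equation}
We use the existence theory in the following form.

\begin{prop}[Song-Tian {\cite[\S\S3--4]{ST}}; see also \cite{BG,GLZ}]\label{STprop}
There is a nonempty Zariski open set $U_0\subset M$ with the following property. For each bounded $\theta$-plurisubharmonic $\vph_0$ with $(\theta+\ddb\vph_0)^n/\Omega\in L^p(\Omega)$ for some $p>1$, equation \eqref{MAflow} has a bounded solution which is smooth on $M\times(0,T]$, continuous on $U_0\times[0,T]$, and equal to $\vph_0$ at $t=0$. On compact subintervals of $(0,T]$, the metrics $\om(t)$ satisfy condition (ii) of Theorem \ref{gradthm}.
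\end{prop}

The statements on all of $M$ are those for an ample class, applied from a small positive time onwards. The last assertion combines the Laplacian estimate, which is polynomial in the inverse distance to the exceptional set of a resolution, with the lower bound for $\p_t\vph$ at positive times. The proposition covers every smooth $\theta$-plurisubharmonic $\vph_0$, because $\om_X^n/\Omega\in L^p(\Omega)$ for $p$ close to $1$.

Since $H$ is big, some multiple $mH$ has a nonzero section $s$ vanishing on $X\setminus(U\cap U_0)$ and on $\Gamma$. We replace $U$ by $\{s\neq0\}$ and set $\rho=\frac1m\log|s|^2$, scaled so that $\rho\leq-1$. The superlevel sets of $\rho$ are compact in $U$, and
$$\theta+\ddb\rho=0\quad\text{on }U.$$
We also add a constant to arrange that $\vph_0\geq0$.

By a \emph{subsolution} we mean a function $v$ which is continuous on $U\times[0,T']$ for some $T'\leq T$, and for $t>0$ is smooth, has $\theta_t+\ddb v>0$, and satisfies \eqref{MAflow} with $\leq$ in place of equality. Parabolic rescaling acts on potentials by
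$$v^{(\alpha)}(t):=\alpha v(t/\alpha)+nt\log\alpha.$$
If $v$ is a subsolution and $\alpha<1$, then so is $v^{(\alpha)}+(1-\alpha)\rho$, since its metric at time $t$ is $\alpha$ times that of $v$ at time $t/\alpha$.

\begin{lemma}\label{complemma}
Let $\vph$ be a solution from Proposition \ref{STprop}, with $\vph_0$ smooth on $U$. If $v$ is a subsolution which is bounded above and $v(0)\leq\vph_0$, then $v\leq\vph$. Moreover, for $t\in(0,T)$ we have, on $U$ and on $M$ respectively,
\begin{equation}\label{AB}
\p_t\vph\leq n+\frac{\vph-\vph_0}t,\qquad R\geq-\frac nt.
\end{equation}
\end{lemma}

\begin{proof} (cf.\ \cite{GLZ}.)
For $\alpha<1$, the function $v^{(\alpha)}+(1-\alpha)(\rho-t)-\vph$ tends to $-\infty$ at $X\setminus U$, uniformly in time. Its maximum is therefore attained. By the maximum principle it is attained at $t=0$, where it is at most $(1-\alpha)\sup|\vph_0|$. Letting $\alpha\uparrow1$ gives $v\leq\vph$.

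The function $\vph^{(\alpha)}+(1-\alpha)\vph_0$ is a subsolution for $\alpha<1$. So is $\frac12(\vph^{(\alpha)}+\vph^{(2-\alpha)})$, by concavity of $\log\det$. Both start at $\vph_0$, so both lie below $\vph$. Differentiating once and twice respectively at $\alpha=1$, we obtain $\vph-t\p_t\vph+nt\geq\vph_0$ and $t^2\p_t^2\vph\leq nt$. Finally, $\p_t^2\vph=-R$.
\end{proof}

In a coordinate chart, we can add to $\vph$ a potential for $\theta$ and $t$ times the logarithm of the density of $\Omega$. Equation \eqref{MAflow} then becomes
\begin{equation}\label{localflow}
\p_tu=\log\det(u_{j\bar k}).
\end{equation}

\begin{prop}[Savin \cite{Sa}, Wang \cite{W}]\label{SWprop}
If smooth, strictly plurisubharmonic solutions of \eqref{localflow} on an open subset of $\mathbb C^n\times\mathbb R$ converge locally uniformly to another such solution, then their spatial Hessians converge locally uniformly.
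\end{prop}

This is the small perturbation theorem. It gives an interior $C^{2,\alpha}$ bound for a solution of a degenerate parabolic equation which is uniformly close to a smooth solution. The constants depend on the operator only near the Hessians of that smooth solution. To obtain an operator defined on all matrices, we may truncate $\log\det$ from below, at a level chosen separately for each solution on a compact set.

\begin{lemma}\label{initlemma}
For a solution from Proposition \ref{STprop}, we have $\om(t)\to\om_0$ as $t\downarrow0$, locally uniformly on any open subset of $U$ where $\om_0$ is smooth and K\"ahler.
\end{lemma}

\begin{proof}
Work with \eqref{localflow} on a small closed coordinate ball, and set $u_0=u(0)$ and $G=\log\det(u_0)_{j\bar k}$. For $z_0$ in the concentric ball of half the radius, consider
$$u_0+tG\pm\delta(|z-z_0|^2+Ct).$$
For fixed large $C$ and all small $\delta>0$, these are a strict supersolution and a strict subsolution while $t\leq\delta$. By continuity of $u$, they enclose $u$ on the parabolic boundary for a time depending on $\delta$ but not on $z_0$. Comparing, and evaluating at $z_0$, we find that $u=u_0+tG+o(t)$ locally uniformly.

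Now let $z_m\to z_\infty$ and $t_m\downarrow0$, and let $\ell_m$ be the first order Taylor polynomial of $u_0$ at $z_m$. The solutions $t_m^{-1}(u-\ell_m)(z_m+\sqrt{t_m}\,z,t_mt)$ converge locally uniformly to the solution $\frac12D^2u_0(z_\infty)(z,z)+tG(z_\infty)$. Apply Proposition \ref{SWprop} at $(z,t)=(0,1)$.
\end{proof}

\subsection{Attaching and truncating the cusp}

Let $d_0$ be the distance function of $(U,\om_0)$, and $d_t$ that of $(M,\om(t))$. Between points of $U$, the latter can be computed using curves in $U$.

\begin{lemma}\label{distlemma}
As $t\downarrow0$, we have $d_t\to d_0$ locally uniformly on $U\times U$.
\end{lemma}

\begin{proof}
By Lemma \ref{initlemma}, the functions $d_t$ are locally equicontinuous and $\limsup d_t\leq d_0$. It remains to prove a lower bound at a fixed pair of points $x,y\in U$. Given $\delta>0$, we smooth $\min\{d_0(x,\cdot),d_0(x,y)\}$ to obtain $f\in C^\infty(U)$ and $L<\infty$ with
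$$|f|\leq L,\qquad|\p f|_{\om_0}\leq1,\qquad f(y)-f(x)\geq d_0(x,y)-\delta.$$

\emph{The cusp.}
Set $r=\log(-\rho)$, and for $\ep\in(0,\frac14)$ define
$$\phi_\ep:=(1-2\ep)\vph_0+\ep(\rho-r).$$
On $U$ we have $-\ddb r=i\p r\wedge\pb r-\theta/|\rho|$, so
$$\theta+\ddb\phi_\ep\geq(1-2\ep)\om_0+\ep\,i\p r\wedge\pb r.$$
This metric is complete, with a cusp along $X\setminus U$. The function $f_\ep:=\zeta(\ep r)f$ has compact support in $U$, and its gradient in the new metric is at most
$$(1-2\ep)^{-1/2}+L\sqrt\ep.$$

\emph{The truncation.}
As in \cite{T}, we compose the potential with a smoothed corner. Let $\mu$ be smooth and convex, with $\mu(s)=0$ for $s\leq-1$ and $\mu(s)=s$ for $s\geq1$. Choose $k\geq1$ so large that $\phi_\ep>1-k$ on $\{r\leq4/\ep\}$, and set
$$\vph_0^\ep:=\mu(\phi_\ep+k)-k.$$
This function is constant near $X\setminus U$, so it is smooth on $X$. It is $\theta$-plurisubharmonic because $0\leq\mu'\leq1$ and $\mu''\geq0$. It agrees with $\phi_\ep$ near the support of $f_\ep$. Since $0\leq r\leq-\rho$ and $\vph_0\geq0$,
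$$(1-2\ep)\vph_0+2\ep\rho\leq\vph^\ep_0\leq\vph_0.$$
Let $\vph^\ep$ be the flow starting at $\vph_0^\ep$, with metrics $\om^\ep(t)$. Whatever the value of $k$, Lemma \ref{complemma} gives
\begin{equation}\label{sandwich}
\vph^{(1-2\ep)}+2\ep\rho\leq\vph^\ep\leq\vph\qquad\text{on }U\times[0,T/2].
\end{equation}
Thus $w:=\vph^\ep-\vph\leq0$ tends to zero locally uniformly on $U\times[0,T/2]$ as $\ep\downarrow0$. By Proposition \ref{SWprop},
\begin{equation}\label{forget}
\om^\ep(t)\to\om(t)\quad\text{locally uniformly on }U,\text{ for each }t\in(0,T/2).
\end{equation}

\emph{The heat flow.}
Fix $t_1\in(0,T/2)$. By Lemma \ref{initlemma} applied to $\vph^\ep$, we can choose $t_0=t_0(\ep)\in(0,t_1)$ with
$$\sup_M|\p f_\ep|_{\om^\ep(t_0)}\leq L_\ep:=(1-2\ep)^{-1/2}+L\sqrt\ep+\ep.$$
This is where the compact support of $f_\ep$, and hence the cusp, is needed. By Proposition \ref{STprop} and \eqref{AB}, Theorem \ref{gradthm} applies to $\om^\ep$ on $[t_0,t_1]$. We obtain a solution $h$ of the heat equation of $\om^\ep$ with
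$$h(t_0)=f_\ep,\qquad|h|\leq L,\qquad|\p h|_{\om^\ep(t)}\leq L_\ep.$$

{\bf Claim:} There is $C$, independent of $\ep$ and $t_1$, such that as $\ep\downarrow0$,
$$h(y,t_1)-h(x,t_1)\geq f(y)-f(x)-Ct_1-o(1).$$

\emph{Proof of Claim:}
Take a closed coordinate ball $K\subset U$ about $x$, and a smooth function $b\geq f$ on $K$ with $b(x)=f(x)$ and $b=L$ on $\p K$. For small $\ep$ we have $f_\ep=f$ on $K$. By Lemma \ref{initlemma}, there is $C_2>0$ with $\ddb b\leq\frac12C_2\,\om(t)$ on $K\times[0,T/2]$.

If $\lambda_j$ are the eigenvalues of $\om(t)$ with respect to $\om^\ep(t)$, then
$$(\p_t-\Delta_{\om^\ep})w=\sum_j(\lambda_j-1-\log\lambda_j)
\geq\tfrac12\operatorname{tr}_{\om^\ep}\om-n.$$
Put $\delta_\ep=\sup_{K\times[0,T/2]}|w|$. Then $b+C_2(w+\delta_\ep+nt)$ is a supersolution of the heat equation of $\om^\ep$, and it lies above $h$ on the parabolic boundary of $K\times[t_0,t_1]$. Hence
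$$h(x,t_1)\leq f(x)+C_2(\delta_\ep+nt_1),$$
where $\delta_\ep\to0$ by \eqref{sandwich}. The same argument for $-h$ at $y$ proves the claim.

For any smooth curve from $x$ to $y$ in $U$, the left-hand side of the claim is at most $L_\ep$ times the $\om^\ep(t_1)$-length of the curve. Let $\ep\downarrow0$, using \eqref{forget}, and then take the infimum over curves. This gives
$$d_{t_1}(x,y)\geq d_0(x,y)-\delta-Ct_1.$$
We finish by letting $t_1\downarrow0$ and then $\delta\downarrow0$.
\end{proof}

\subsection{Noncollapsing}

We must still show that no long thin region remains near $X\setminus U$. Fix a resolution $Y\to X$ which is an isomorphism over $M$, and a smooth volume form $dV$ on $Y$ of total mass one. Write $|S|=\int_SdV$. In this subsection, constants are independent of $t\in(0,T)$.

\begin{lemma}\label{Lplemma}
For some $p_1>1$, the densities $\om(t)^n/dV$ are uniformly bounded in $L^{p_1}(dV)$.
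\end{lemma}

\begin{proof}
By condition (b) of Definition \ref{datadef}, the logarithmic norm of a section defining a multiple of $\Gamma$ provides a function $\xi\leq0$ with $\ddb\xi=\chi-\beta\theta$ on $U$. The klt condition says that $e^{-\xi}\Omega/dV\in L^q$ for some $q>1$.

Fix $t$, and set $w=(\vph(t)-\vph_0)/t$ and $v=w+\xi-\beta\vph_0\leq w$. By \eqref{AB}, on $U$ we have
\begin{equation}\label{veq}
\om(t)=(1+\beta t)\om_0+t\,\ddb v,\qquad\om(t)^n\leq Ce^ve^{-\xi}\Omega.
\end{equation}
The functions $v_\delta=(1-\delta)v+\delta t^{-1}(1+\beta t)(\rho-\vph_0)$ tend to $-\infty$ at $X\setminus U$, and
$$(1+\beta t)\om_0+t\,\ddb v_\delta=(1-\delta)\om(t).$$
Apply the comparison principle for Monge-Amp\`ere masses on the relatively compact set $\{v_\delta>s\}$. For $s\geq0$ this set lies in $\{v>s\}$, and letting $\delta\downarrow0$ gives
$$\int_{\{v>s\}}\om(t)^n\leq(1+\beta t)^n\int_{\{v>s\}}\om_0^n.$$
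Since $w$ is the time average of $\p_t\vph$, Jensen's inequality gives $\int e^w\Omega\leq\sup_\tau\int\om(\tau)^n\leq C$. The set $\{v>s\}$ therefore has $\Omega$-measure at most $Ce^{-s}$. By H\"older's inequality, the right-hand side above is at most $Ce^{-(1-1/p)s}$.

Together with \eqref{veq}, this shows that for every Borel set $S$ and every $s\geq0$,
$$\int_S\om(t)^n\leq Ce^{-(1-1/p)s}+Ce^s|S|^{1-1/q}.$$
Optimising in $s$ gives $\int_S\om(t)^n\leq C|S|^\gamma$ for some $\gamma\in(0,1)$. Taking $S$ to be a superlevel set of the density, we see that any $p_1<1/(1-\gamma)$ will do.
\end{proof}

The next estimate is of a known type \cite{GPSS1,GPSS2,GT}. We give a proof adapted to our incomplete metrics, using the auxiliary equation method of those papers and the iteration of \cite{Ca}.

\begin{lemma}\label{vollemma}
There is $c>0$ such that every ball of radius $s\leq1$ in $(M,\om(t))$ has volume at least $cs^{4n}$.
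\end{lemma}

\begin{proof}
Let $G\subset M$ be open, with $m:=\int_G\om(t)^n\in(0,1]$. By interpolation between $L^1$ and $L^{p_1}$, the measure $(1+m^{-1/2}1_G)\,\om(t)^n$ has density uniformly bounded in $L^{p_2}$, where $p_2=2p_1/(p_1+1)>1$. Its mass is bounded above and away from zero. By the existence theorem and uniform estimate of \cite{EGZ}, there is a $\theta$-plurisubharmonic function $v$ on $Y$ with $|v|\leq C$, whose Monge-Amp\`ere measure is the appropriate constant multiple of this measure.

Put $w=v/2-\vph(t)$. As $\theta_t\geq\theta/2$, we have $\ddb w\geq\frac12(\theta+\ddb v)-\om(t)$. The mixed Monge-Amp\`ere inequality \cite{Di} now shows that, weakly on $G$,
$$\Delta w\geq2c_1m^{-1/2n}-n\geq c_1m^{-1/2n}$$
for a uniform $c_1>0$, provided $m$ is below a uniform constant $m_0$. Being bounded and subharmonic, $w$ lies in $W^{1,2}_{\rm loc}(G)$. We test against $u^2e^w$, where $u$ is Lipschitz with compact support in $G$, and obtain
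$$c_1m^{-1/2n}\int u^2e^w\leq\int|\p u|^2e^w.$$

Let $G$ be the ball of radius $s$ about $x\in M$, and write $\mathcal V(s)$ for its volume. Take $u=\eta_k\cdot(\frac34s-d_t(x,\cdot))_+$ and let $k\to\infty$, using Lemma \ref{cutlemma}. Since $|w|\leq C$, we get
$$s^2\,\mathcal V(s/2)\leq C\,\mathcal V(s)^{1+1/2n}\qquad\text{whenever }\mathcal V(s)\leq m_0.$$
Thus $y(s)=s^{-4n}\mathcal V(s)$ satisfies $y(s/2)\leq Cy(s)^{1+1/2n}$ under the same condition. If $y(s)$ were below a small uniform constant for some $s\leq1$, iteration would give $y(2^{-j}s)\to0$. This is impossible, because the metric is smooth near $x$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}

The potentials are bounded, so the total volumes are cohomological, and $\int_M\om(t)^n\to\int_U\om_0^n$. Given $s\in(0,1]$, choose a compact set $K\subset U$ with $\int_{U\setminus K}\om_0^n<cs^{4n}$, where $c$ is from Lemma \ref{vollemma}. By Lemma \ref{initlemma}, the set $M\setminus K$ has $\om(t)$-volume less than $cs^{4n}$ for small $t$. Hence every point of $M$ lies within $d_t$-distance $s$ of $K$.

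For any $z\in U$, Lemma \ref{distlemma} applied on $K\cup\{z\}$ now gives $d_0(z,K)\leq s$. As $s$ was arbitrary, $(U,d_0)$ is totally bounded. So is each $(M,d_t)$, by Lemma \ref{vollemma} and finiteness of the volume.

Finally, $d_t\to d_0$ uniformly on $K\times K$. The Gromov-Hausdorff distance between the completions therefore has upper limit at most $2s$ as $t\downarrow0$. \qed

\begin{proof} (Corollary \ref{mmpcor}.)
Song and Tian \cite[\S5]{ST} show that the limiting current, transferred to $X$, has bounded potentials and $L^p$ density for some $p>1$, and is a smooth K\"ahler metric on a Zariski open set. The continuation is the weak flow from this current. So we need only check (a) and (b) of Definition \ref{datadef}.

After a divisorial contraction $H$ is ample, which gives (a). For large rational $\beta$ the divisor $\beta H-K_X$ is ample, and we take $m\Gamma$ to be a general member of $|m(\beta H-K_X)|$ for large divisible $m$.

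For a flip $X^-\to Z\leftarrow X$, the limiting classes $H^-$ and $H$ are pulled back from an ample class on $Z$. Since $K_X$ is ample over $Z$, condition (a) holds. Since $-K_{X^-}$ is ample over $Z$, the preceding construction gives a klt pair $(X^-,\Gamma^-)$ with $K_{X^-}+\Gamma^-\sim_\Q\beta H^-$. Let $\Gamma$ and $\Gamma_Z$ be the transforms of $\Gamma^-$. Both contractions are small, so $K_{X^-}+\Gamma^-$ and $K_X+\Gamma$ are both pull-backs of $K_Z+\Gamma_Z$. The two pairs have the same discrepancies, and (b) follows.
\end{proof}

\section{Singular K\"ahler-Einstein metrics}\label{KEsect}

We now prove Theorem \ref{KEthm}. Here $\om=\theta+\ddb\vph$, with $\theta$ a K\"ahler form on $X$ and $\vph$ bounded. On $M=X_{\rm reg}$ we have $\om^n=e^{-\lambda\vph}\Omega$ and $\Ric(\om)=\lambda\om$. Let $\hat X$ be the completion of $(M,\om)$. We use the following known facts.

\begin{enumerate}
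\item[(1)] The Laplacian estimate on a resolution (\cite[\S3]{EGZ}, \cite[Appendix B]{BBEGZ}), together with the equation for $\om^n$, gives condition (ii) of Theorem \ref{gradthm}.
\item[(2)] The space $\hat X$ is compact and satisfies a Sobolev inequality, and the $W^{1,2}$ eigenfunctions of its Laplacian are bounded \cite{GPSS2}.
\item[(3)] If all these eigenfunctions have bounded gradient on $M$, then $\hat X$ is a noncollapsed $\mathrm{RCD}(\kappa,2n)$ space. This is Honda's criterion \cite{Ho}, whose other hypotheses are verified in \cite[\S2]{Sz}.
\item[(4)] If $\hat X$ is a noncollapsed RCD space, then it is homeomorphic to $X$ \cite[\S3]{Sz}.
\end{enumerate}

It therefore suffices to prove the following.

{\bf Claim:} If $u\in W^{1,2}\cap L^\infty$ is real and $\Delta u=-\nu u$ on $M$, then $|\p u|$ is bounded.

For small $t_1>0$, the flow $\om(t)=(1-\lambda t)\om$ satisfies the hypotheses of Theorem \ref{gradthm} on $[0,t_1]$. Its heat equation has the solution $c(t)u$, where
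$$c(t)=\exp\left(-\nu\int_0^t\frac{ds}{1-\lambda s}\right)>0.$$
Let $h_k$ be the solution given by Theorem \ref{gradthm} with initial value $\eta_ku\in C_c^\infty(M)$. Lemma \ref{MPlemma}, applied to $\pm(h_k-c(t)u)$, shows that $h_k(t_1)\to c(t_1)u$ in $L^1$. On the other hand,
$$t_1\,|\p h_k(t_1)|^2_{\om(t_1)}\leq\sup_Mu^2$$
for every $k$. This bound passes to the limit, which proves the claim and the theorem. \qed

\begin{thebibliography}{99}
\parskip=0pt

\bibitem{AV} A. Andreotti and E. Vesentini, \emph{Carleman estimates for the Laplace-Beltrami equation on complex manifolds.} Publ. Math. IH\'ES {\bf 25} (1965).

\bibitem{BT} E. Bedford and B.A. Taylor, \emph{A new capacity for plurisubharmonic functions.} Acta Math. {\bf 149} (1982).

\bibitem{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties.} J. Reine Angew. Math. {\bf 751} (2019).

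\bibitem{BG} S. Boucksom and V. Guedj, \emph{Regularizing properties of the K\"ahler-Ricci flow.} In Lecture Notes in Math. {\bf 2086}, Springer (2013).

\bibitem{Ca} G. Carron, \emph{In\'egalit\'es isop\'erim\'etriques de Faber-Krahn et cons\'equences.} S\'emin. Congr. {\bf 1}, Soc. Math. France (1996).

\bibitem{CHL} L. Chen, M. Hallgren and L. Lavoyer, \emph{Expanding soliton models for K\"ahler-Ricci flow near conical singularities.} arXiv:2604.04223.

\bibitem{De} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\pb$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete.} Ann. Sci. \'Ec. Norm. Sup. {\bf 15} (1982).

\bibitem{DGGZ} A. Deruelle, V. Guedj, H. Guenancia and A. Zeriahi, \emph{K\"ahler-Ricci flows coming out of metric spaces.} Preprint (2025).

\bibitem{Di} S. Dinew, \emph{An inequality for mixed Monge-Amp\`ere measures.} Math. Z. {\bf 262} (2009).

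\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry.} Acta Math. {\bf 213} (2014).

\bibitem{EGZ} P. Eyssidieux, V. Guedj and A. Zeriahi, \emph{Singular K\"ahler-Einstein metrics.} J. Amer. Math. Soc. {\bf 22} (2009).

\bibitem{FR} M. Flaim and A. Royo Abrego, \emph{Ricci flow from Reshetnyak surfaces.} arXiv:2612.02291.

\bibitem{FGS} X. Fu, B. Guo and J. Song, \emph{RCD structures on singular K\"ahler spaces in complex dimension three.} Preprint (2025).

\bibitem{GLZ} V. Guedj, C.H. Lu and A. Zeriahi, \emph{Pluripotential K\"ahler-Ricci flows.} Geom. Topol. {\bf 24} (2020).

\bibitem{GT} V. Guedj and T.D. T\^o, \emph{K\"ahler families of Green's functions.} J. \'Ec. polytech. Math. {\bf 12} (2025).

\bibitem{GPSS1} B. Guo, D.H. Phong, J. Song and J. Sturm, \emph{Diameter estimates in K\"ahler geometry.} Comm. Pure Appl. Math. {\bf 77} (2024).

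\bibitem{GPSS2} B. Guo, D.H. Phong, J. Song and J. Sturm, \emph{Sobolev inequalities on K\"ahler spaces.} arXiv:2311.00221.

\bibitem{GS} B. Guo and J. Song, \emph{Nash entropy, Calabi energy and geometric regularization of singular K\"ahler metrics.} Preprint (2025).

\bibitem{Ho} S. Honda, \emph{Bakry-\'Emery conditions on almost smooth metric measure spaces.} Anal. Geom. Metr. Spaces {\bf 6} (2018).

\bibitem{MT} R.J. McCann and P.M. Topping, \emph{Ricci flow, entropy and optimal transportation.} Amer. J. Math. {\bf 132} (2010).

\bibitem{Sa} O. Savin, \emph{Small perturbation solutions for elliptic equations.} Comm. Partial Differential Equations {\bf 32} (2007).

\bibitem{So} J. Song, \emph{Riemannian geometry of K\"ahler-Einstein currents.} arXiv:1404.0445.

\bibitem{ST} J. Song and G. Tian, \emph{The K\"ahler-Ricci flow through singularities.} Invent. Math. {\bf 207} (2017). arXiv:0909.4898.

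\bibitem{SW} J. Song and B. Weinkove, \emph{Contracting exceptional divisors by the K\"ahler-Ricci flow.} Duke Math. J. {\bf 162} (2013); Part II, Proc. London Math. Soc. {\bf 108} (2014).

\bibitem{SY} J. Song and Y. Yuan, \emph{Metric flips with Calabi ansatz.} Geom. Funct. Anal. {\bf 22} (2012).

\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Singular K\"ahler-Einstein metrics and RCD spaces.} arXiv:2408.10747.

\bibitem{T} P.M. Topping, \emph{Uniqueness and nonuniqueness for Ricci flow on surfaces: Reverse cusp singularities.} Int. Math. Res. Not. (2012). arXiv:1010.2795.

\bibitem{W} Y. Wang, \emph{Small perturbation solutions for parabolic equations.} Indiana Univ. Math. J. {\bf 62} (2013).

\end{thebibliography}
\end{document}
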